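\documentclass[twoside, 12pt]{amsart}
\usepackage[letterpaper,hmargin=1.25in,vmargin=1.3in]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\gmu}{\boldsymbol{\mu}}
\newcommand{\gSL}{\operatorname{\mathbf{SL}}}
\newcommand{\gGL}{\operatorname{\mathbf{GL}}}
\newcommand{\gPGL}{\operatorname{\mathbf{PGL}}}
\newcommand{\gPGSp}{\operatorname{\mathbf{PGSp}}}
\newcommand{\gSO}{\operatorname{\mathbf{SO}}}
\newcommand{\gSpin}{\operatorname{\mathbf{Spin}}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\red}{\operatorname{red}}
\newcommand{\spe}{\operatorname{sp}}
\newcommand{\Nm}{\operatorname{N}}
\newcommand{\nr}{\operatorname{nr}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
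\newcommand{\C}{\mathbb{C}}
\newcommand{\Fp}{\mathbb{F}_{p}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}

\title[Noether's problem in a homogeneous Dynkin type]
{Noether's problem for semisimple groups of a homogeneous Dynkin type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $S$ be a simple simply connected group with nontrivial center over an algebraically closed field of characteristic $0$. We prove that some central quotient of a power of $S$ has a classifying space which is not universally $\CH_{0}$-trivial, hence not retract rational. Thus Noether's problem has a negative answer in each of the homogeneous Dynkin types $A_{m}$, $B_{m}$, $C_{m}$, $D_{m}$, $E_{6}$, $E_{7}$. In particular, it fails for groups of exceptional type, whose unramified cohomology is known to be trivial in degrees at most $3$.
\end{abstract}

\maketitle

\section{Introduction}

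Let $G$ be a linear algebraic group over a field $F$. Choose a representation of $G$ with a dense open subset $U$ which is the total space of a $G$-torsor $U\to U/G$. The stable birational class of $U/G$ depends only on $G$, and we refer to any such quotient as the classifying space $BG$.

Noether's problem for $G$ is to decide whether $BG$ is stably rational, or at least retract rational. Saltman \cite{Sal} found finite groups for which the answer is negative over $\C$. The case of a smooth connected group over an algebraically closed field is a long-standing question (see \cite{CTS}, \cite{MerSurvey}). In characteristic $p\geq 5$, Erol and Valloni \cite{EV} recently obtained counterexamples among infinitesimal group schemes.

Let $F$ be algebraically closed of characteristic $0$ and let $G$ be connected. The usual obstruction to retract rationality is the unramified cohomology $H^{d}_{\nr}(F(BG))$. It vanishes for $d=1,2$ by Bogomolov \cite{Bog}. For $d=3$, it vanishes for $\gPGL_{n}$ \cite{Sal2}, for simply connected groups \cite{Mer2002}, \cite{Gar}, for simple groups \cite{Mer16}, and for semisimple groups of type $A$ \cite{Mer18} and of types $B$, $C$, $D$ \cite{BaekBCD}. Baek \cite{Baek} completed the list of homogeneous Dynkin types by proving the vanishing for all groups whose simple factors are exceptional.

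We show that the rationality question behind these results has a negative answer in every homogeneous type that contains more than one isogeny form. For a smooth projective variety $X$, let $A_{0}(X)\subset \CH_{0}(X)$ be the group of classes of degree $0$.

\begin{theorem}\label{mainintro}
Let $S$ be a simple simply connected group over an algebraically closed field $F$ of characteristic $0$ and let $p$ be a prime dividing the order of the center of $S$. Then there are an integer $n$, a central subgroup $C\subset S^{n}$ of exponent $p$, and a field extension $L/F$ such that
\[A_{0}(X_{L})/p\neq 0\]
for every smooth projective model $X$ of $B(S^{n}/C)$. In particular, $B(S^{n}/C)$ is neither stably rational nor retract rational.
\end{theorem}

The theorem covers $E_{6}$, $E_{7}$, and every classical type of every rank. In the remaining types $G_{2}$, $F_{4}$, $E_{8}$ the center is trivial, so the problem for semisimple groups is the problem for the simple group. In types $A$ and $C$ the group $S^{n}$ is special, and in types $E_{6}$ and $E_{7}$ the space $BS$ is stably rational over $\C$ by a result of Bogomolov recalled in \cite[\S1]{Baek}. Hence the stable rationality of $BG$ is not invariant under isogeny.

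By \cite[Theorem 2.11]{MerCyc}, the groups $G=S^{n}/C$ of Theorem \ref{mainintro} admit nonconstant unramified elements over $F(BG)$ in some cycle module. We do not determine whether Galois cohomology in degrees at least $4$ contains such elements, and we give no explicit value of $n$. Noether's problem for simple groups, such as $\gPGL_{n}$, $\gSpin_{n}$, and the adjoint groups of types $E_{6}$ and $E_{7}$, is not settled here.

The proof uses the Tits classes of a $G$-torsor. These are $n$ Brauer classes, subject to linear relations prescribed by $C$, as in \cite{Mer18} and \cite{Baek}. We consider a product $u$ of some of them. We do not need $u$ to be unramified. We show instead that its \emph{reduction} at a valuation of residue characteristic $p$ is unramified (Proposition \ref{unramified}), and that this suffices to define an invariant of zero-cycles (Proposition \ref{zerocycles}). After reduction, a Tits class becomes a logarithmic differential $2$-form, and the group $S$ enters only through a sharp bound for the rank of this form (Proposition \ref{titsclasses}). For classical groups the bound comes from the index. For $E_{6}$ and $E_{7}$ the index gives too weak a bound, and we use the cohomology of the topological classifying space. The relations are chosen so that the $2$-forms are, up to a common scalar, products of $1$-forms. The Cartier operator then forces the polar parts of these $1$-forms to be defined over $\Fp$, and this is excluded by a finite set of Steinberg relations on a power of an ordinary elliptic curve.

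Several ideas are borrowed. Differential forms in characteristic $p$ were introduced as an obstruction to rationality by Koll\'ar \cite{Kol} and applied to zero-cycles by Totaro \cite{Tot}. They appear in Noether's problem for finite groups and finite group schemes in \cite{AV} and \cite{EV}. The use of ordinary reduction to show that a class does not vanish at the generic point goes back to Bloch and Esnault \cite{BE}. Condition (B) of Section \ref{charp} is modeled on Bogomolov's description of the unramified Brauer group \cite{Bog}, and the passage from a function field to a finite set of relations follows the idea of Bogomolov and Tschinkel \cite{BT}.

Section \ref{prelim} fixes notation for symbols and differential forms. In Section \ref{tits} we bound the Tits classes type by type. Section \ref{charp} contains the argument in characteristic $p$. The group $G$ and the invariant of zero-cycles are constructed in Section \ref{cycles}, and Theorem \ref{mainintro} is proved in Section \ref{final}.

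\section{Preliminaries on symbols and differential forms}\label{prelim}

We fix a prime $p$ and write $k_{*}(L)=K^{M}_{*}(L)/p$ for the Milnor ring of a field $L$ modulo $p$. For a discrete valuation with uniformizer $\pi$, we denote by $\partial$ the residue map, normalized by $\partial\{\pi,u_{1},\ldots,u_{j}\}=\{\bar{u}_{1},\ldots,\bar{u}_{j}\}$ for units $u_{i}$. The specialization $\spe$ is the ring homomorphism given by $\spe\{u\pi^{m}\}=\{\bar{u}\}$. We use the standard compatibilities of norms with residues and with base change (see \cite[Chapter 7]{GS}).

\subsection{Exterior algebras}
Let $\Omega$ be a vector space over a field. Products in $\Lambda\Omega$ will usually be written by juxtaposition. The \emph{length} of $\omega\in\Lambda^{2}\Omega$ is the least number of decomposable elements with sum $\omega$. The \emph{support} of $\omega$ is the smallest subspace $T$ with $\omega\in\Lambda^{2}T$; its dimension is twice the length.

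If $\omega=\sum\sigma_{i}$ with $\sigma_{i}$ decomposable, the divided power $\gamma_{j}(\omega)$ is the $j$-th elementary symmetric function of the $\sigma_{i}$. It depends only on $\omega$, and $\omega$ has length at most $r$ if and only if $\gamma_{r+1}(\omega)=0$. We have the polarization identity
\begin{equation}\label{polar}
\omega_{0}\omega_{1}\cdots\omega_{r}=\sum_{I\subset\{0,\ldots,r\}}(-1)^{r+1-|I|}\,\gamma_{r+1}\Big(\sum_{i\in I}\omega_{i}\Big).
\end{equation}
We shall also use two elementary facts.
\begin{itemize}
\item[(a)] A nonzero element of $\Lambda^{j}\Omega$ is annihilated by at most $j$ linearly independent vectors.
\item[(b)] If $0\neq x\in\Lambda T$ and $y\in\Lambda\Omega$ has nonzero image in $\Lambda(\Omega/T)$, then $xy\neq 0$.
\end{itemize}

\subsection{Logarithmic forms}\label{logforms}
Let $\kappa$ be a field of characteristic $p$ and let $\Omega^{*}_{\kappa}$ be its algebra of absolute differential forms. The ring homomorphism $\dlog:k_{*}(\kappa)\to\Omega^{*}_{\kappa}$ is injective by the theorem of Bloch, Kato, and Gabber \cite[Theorem 2.1]{BK}. The kernel of $d:\kappa\to\Omega^{1}_{\kappa}$ is $\kappa^{p}$. The Cartier operator $\mathcal{C}$ on closed $1$-forms is additive and satisfies
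\[\mathcal{C}(df)=0,\qquad \mathcal{C}(h^{p}\dlog f)=h\dlog f.\]

We define the \emph{length} of $\beta\in k_{2}(\kappa)$ to be the length of $\dlog\beta$. It does not increase under field extensions. Given a discrete valuation on $\kappa$ with uniformizer $\pi$ and residue field $\lambda$, we adjoin a basis vector $\tau$ to $\Omega^{1}_{\lambda}$ and define a ring homomorphism
\[\delta:k_{*}(\kappa)\to\Lambda(\Omega^{1}_{\lambda}\oplus\lambda\tau),\qquad \delta\{u\pi^{m}\}=\dlog\bar{u}+m\tau.\]
It satisfies
\begin{equation}\label{delta}
\delta(z)=\dlog\spe(z)+\tau\dlog\partial(z).
\end{equation}

\begin{lemma}\label{lengthdelta}
If $\beta\in k_{2}(\kappa)$ has length at most $r$, then so does $\delta(\beta)$.
\end{lemma}
\begin{proof}
Write $\beta$ as a sum of symbols and let $z$ be their $(r+1)$-st elementary symmetric function. Then $\dlog z=\gamma_{r+1}(\dlog\beta)=0$, so $z=0$. Hence $\gamma_{r+1}(\delta(\beta))=\delta(z)=0$.
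\end{proof}

\subsection{Reduction of symbols}
Fix an extension $v:\Qb^{\times}\to\Q$ of the $p$-adic valuation. By a \emph{valued field} $(L,w)$ we mean a field $L\supset\Qb$ with a valuation $w:L^{\times}\to\Q$ extending $v$. Its residue field $\kappa(w)$ has characteristic $p$. Every element of $L^{\times}$ has the form $cu$, where $u$ is a unit and $c\in\Qb^{\times}$, and such a constant $c$ is a $p$-th power. Hence there is a ring homomorphism
\[\red_{w}:k_{*}(L)\to k_{*}(\kappa(w)),\qquad \red_{w}\{cu\}=\{\bar{u}\}.\]
The Steinberg relation is checked as for the usual specialization map. The maps $\red_{w}$ commute with extensions of valued fields.

\section{Tits classes for simple groups}\label{tits}

For a field $L\supset\Qb$ we identify $H^{2}(L,\gmu_{p})$ with $k_{2}(L)$, using a fixed primitive $p$-th root of unity and the theorem of Merkurjev and Suslin \cite{MS}. Let $S$ be a simple simply connected group over $\Qb$ with a central subgroup $\gmu\simeq\gmu_{p}$. The \emph{Tits class} of an $S/\gmu$-torsor over $L$ is its image under the connecting map
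\[H^{1}(L,S/\gmu)\to H^{2}(L,\gmu)=k_{2}(L).\]

\begin{lemma}\label{index}
Let $(L,w)$ be a valued field. If the index of $\alpha\in k_{2}(L)$ divides $p^{r}$, then $\red_{w}(\alpha)$ has length at most $r$.
\end{lemma}
\begin{proof}
Extend $w$ to a splitting field of $\alpha$ of degree at most $p^{r}$, and let $\kappa'/\kappa$ be the residue extension. It is a separable extension followed by at most $r$ purely inseparable extensions of degree $p$. Therefore the kernel $T$ of $\kappa'\otimes\Omega^{1}_{\kappa}\to\Omega^{1}_{\kappa'}$ has dimension at most $r$. The form $\dlog\red_{w}(\alpha)$ vanishes in $\Omega^{2}_{\kappa'}$. Hence it lies in the ideal generated by $T$, and its length is at most $r$.
\end{proof}

\begin{lemma}\label{exceptional}
Let $S$ be of type $E_{6}$ with $p=3$, or of type $E_{7}$ with $p=2$, and let $\gmu$ be its center. Let $\alpha$ be the Tits class of an $S/\gmu$-torsor over a field $L\supset\Qb$, written as a sum of symbols $\sum\sigma_{i}$. Then $\sum_{i<j}\sigma_{i}\sigma_{j}=0$ in $k_{4}(L)$.
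\end{lemma}
\begin{proof}
Put $\bar{S}=S/\gmu$. Let $m=3$ for $E_{6}$ and $m=4$ for $E_{7}$. We embed $\Qb$ in $\C$, and in this proof $BS$ and $B\bar{S}$ denote topological classifying spaces. We first show that
\begin{equation}\label{Hfive}
H^{5}(B\bar{S},\Z)=0.
\end{equation}
Consider the fibration $BS\to B\bar{S}\to K(\Z/p,2)$. The space $BS$ is $3$-connected, $H^{5}(BS,\Z)=0$, and $H^{4}(BS,\Z)=\Z q$, where $q$ restricts on a maximal torus to the Weyl invariant quadratic form with value $1$ on the coroots. By the Serre spectral sequence, $H^{5}(B\bar{S},\Z)$ is the cokernel of the transgression
\[\Z q\to H^{5}(K(\Z/p,2),\Z)\simeq\Z/m.\]
If $jq$ is in the kernel, then it comes from $H^{4}(B\bar{S},\Z)$, so it takes integral values on the coweight lattice. The value of $q$ on a minuscule coweight is $2/3$ for $E_{6}$ and $3/4$ for $E_{7}$. Hence $m$ divides $j$. Thus the transgression is surjective, which proves (\ref{Hfive}).

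Let $P\in H^{4}(B\bar{S},\Z/m)$ be the square of the universal Tits class if $p=3$, and its Pontryagin square if $p=2$. By (\ref{Hfive}), $P$ is the reduction of an integral class $c$. The space $H^{4}(B\bar{S},\Q)$ is spanned by the second Chern class of the adjoint representation, so a nonzero multiple of $c$ is a multiple of this Chern class.

Write $\sigma_{i}=\{x_{i},y_{i}\}$. We may assume that $L=\Qb(Y)$ for a smooth variety $Y$. After shrinking $Y$, the torsor extends to $Y$, its adjoint vector bundle is trivial, the $x_{i}$ and $y_{i}$ are units, and the Tits class on $Y$ is the reduction modulo $p$ of
\[a=\sum_{i}(x_{i})\cup(y_{i})\in H^{2}(Y,\Z/m).\]
Then $c$ pulls back to a torsion class in $H^{4}(Y(\C),\Z)$ whose reduction modulo $m$ is $a^{2}$.

We now argue as in \cite{CTV}. By the norm residue theorem \cite{Voe}, the reduction maps $H^{3}(L,\Z/p^{i+j})\to H^{3}(L,\Z/p^{j})$ are surjective. Hence the maps
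\begin{equation}\label{inj}
H^{4}(L,\Z/p^{i})\to H^{4}(L,\Z/p^{i+j})
\end{equation}
induced by multiplication by $p^{j}$ are injective. It follows that the reduction of an integral torsion class vanishes at the generic point of $Y$. Therefore
\[0=a^{2}=2\sum_{i<j}(x_{i})\cup(y_{i})\cup(x_{j})\cup(y_{j})\quad\text{in } H^{4}(L,\Z/m).\]
We can cancel the factor $2$, using (\ref{inj}) when $p=2$, and obtain the required equality in $H^{4}(L,\Z/p)=k_{4}(L)$.
\end{proof}

The point of the next statement is that the same integer $r$ occurs in both parts.

\begin{proposition}\label{titsclasses}
Let $S$ be a simple simply connected group over $\Qb$ whose center has order divisible by $p$. There are a central subgroup $\gmu\simeq\gmu_{p}$ and an integer $r\geq 1$ with the following properties.
\begin{itemize}
\item[(i)] Over any field $L\supset\Qb$, every sum of at most $r$ symbols is the Tits class of an $S/\gmu$-torsor.
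\item[(ii)] Over any valued field $(L,w)$, the reduction of the Tits class of an $S/\gmu$-torsor has length at most $r$.
\end{itemize}
\end{proposition}
\begin{proof}
We make the following choices, where $v_{p}$ is the $p$-adic valuation on $\Z$.
\[
\begin{array}{c|cccccc}
\text{type} & A_{m-1} & B_{m} & C_{m} & D_{m} & E_{6} & E_{7}\\ \hline
S/\gmu & \gSL_{m}/\gmu_{p} & \gSO_{2m+1} & \gPGSp_{2m} & \gSO_{2m} & \text{adjoint} & \text{adjoint}\\
r & v_{p}(m) & m & v_{2}(2m) & m-1 & 1 & 1
\end{array}
\]
We refer to \cite{KMRT} for the torsors under the classical groups. In type $A_{m-1}$ the Tits classes are exactly the classes killed by $p$ whose index divides $m$. In type $C_{m}$ they are exactly the classes killed by $2$ whose index divides $2m$. In both cases these are the elements of $k_{2}(L)$ of index dividing $p^{r}$. This gives (i), and (ii) follows from Lemma \ref{index}.

In types $B$ and $D$ the Tits classes are the Clifford invariants of the quadratic forms of trivial discriminant and of dimension $2r+1$ and $2r+2$, respectively. Their index divides $2^{r}$, so Lemma \ref{index} gives (ii). For (i), let $\varphi$ be a form of dimension $2j$ and trivial discriminant, scaled so that it represents $-1$. The form $\varphi\perp\langle\langle x,y\rangle\rangle$ is isotropic. Removing a hyperbolic plane leaves a form of dimension $2j+2$ whose Clifford invariant differs from that of $\varphi$ by $\{x,y\}$. By induction, every sum of $r$ symbols is obtained in dimension $2r+2$. Scaling once more and removing a summand $\langle 1\rangle$, we obtain it in dimension $2r+1$.

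In types $E_{6}$ and $E_{7}$, applying $\dlog\circ\red_{w}$ to the identity of Lemma \ref{exceptional} gives $\gamma_{2}(\dlog\red_{w}\alpha)=0$, which is (ii). The subgroups $\mathbf{G}_{2}\times\gSL_{3}\subset\mathbf{E}_{6}$ and $\mathbf{F}_{4}\times\gSL_{2}\subset\mathbf{E}_{7}$ provide a homomorphism $\gSL_{p}\to S$ which is an isomorphism on centers. The torsors induced from $\gPGL_{p}$ give (i).
\end{proof}

\section{Unramified classes in characteristic $p$}\label{charp}

Fix $r\geq 1$ and set $N=r(4r+1)$, so that $N\geq 5$. In this section and the next, we are given a finite dimensional $\Fp$-vector space $V$, elements $e_{1},\ldots,e_{2N}\in V$, and a subspace $R\subset\Lambda^{2}V$ satisfying the following condition.
\begin{itemize}
\item[(B)] If $\ell,\ell'\in V^{*}$ and $\ell\wedge\ell'$ vanishes on $R$, then it vanishes on $e_{i}\wedge e_{j}$ for all $i$ and $j$.
\end{itemize}
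Let $\Sigma\subset\Lambda^{2}V$ be the finite set of elements of length at most $r$. For an $\Fp$-linear map $\phi$ from $\Lambda^{2}V$ to the degree $2$ part of a graded ring, we put
\[u(\phi)=\prod_{i=1}^{N}\phi(e_{2i-1}\wedge e_{2i}).\]

We begin with a variant of the classical description of linear maps preserving decomposable elements (compare \cite{Wes}). Our hypothesis concerns only $\Fp$-points, so we give a full proof.

\begin{lemma}\label{linear}
Let $\Omega$ be a vector space over a field $\lambda$ of characteristic $p$. Let $\phi:\Lambda^{2}V\to\Lambda^{2}\Omega$ be an $\Fp$-linear map such that $u(\phi)\neq 0$ and $\phi(s)$ has length at most $r$ for all $s\in\Sigma$. Then there are $c\in\lambda^{\times}$ and an $\Fp$-linear map $\psi:V\to\Omega$ such that
\[\phi(a\wedge b)=c\,\psi(a)\psi(b)\quad\text{for all } a,b\in V.\]
\end{lemma}
\begin{proof}
Write $[a,b]=\phi(a\wedge b)$ and $\omega_{i}=[e_{2i-1},e_{2i}]$. We first observe:
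\begin{itemize}
\item[$(*)$] if $T\subset\Omega$ has dimension at most $4r$, then some product of $r$ of the $\omega_{i}$ is nonzero in $\Lambda(\Omega/T)$.
\end{itemize}
Otherwise, dividing the factors of $u(\phi)$ into $4r+1$ blocks of size $r$, we would find that $u(\phi)$ lies in the $(4r+1)$-st power of the ideal generated by $T$. This power is zero.

\smallskip
\emph{Step 1. The product $[a,b][a',b']$ is alternating in its four arguments.}
It suffices to show that $[a,b][a,b']=0$. Let $T$ be the sum of the supports of $[a,b]$ and $[a,b']$. By $(*)$ there is a set $I$ of $r-1$ indices such that $\prod_{i\in I}\omega_{i}$ is nonzero in $\Lambda(\Omega/T)$. The subspace $a\wedge V+\sum_{i\in I}e_{2i}\wedge V$ is contained in $\Sigma$, so $\gamma_{r+1}\circ\phi$ vanishes on it. By (\ref{polar}),
\[[a,b][a,b']\prod_{i\in I}\omega_{i}=0,\]
and (b) gives $[a,b][a,b']=0$. It follows that any product of brackets is alternating in all its arguments.

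\smallskip
\emph{Step 2. Every $[a,b]$ is decomposable.}
Suppose that $\omega=[a,b]$ has length at least $2$, and let $T$ be its support. No nonzero vector annihilates $\omega$. Choosing a complement to $T$ and comparing components, we see that every element of $\Lambda^{2}\Omega$ annihilating $\omega$ lies in $\Lambda^{2}T$. By Step 1, this applies to $[a,a']$ and $[b,b']$ for all $a',b'\in V$. Hence
\[\omega\,[a',b']=-[a,a'][b,b']\in\Lambda^{4}T.\]
Therefore $[a',b']$ vanishes in $\Lambda^{2}(\Omega/T)$ for all $a',b'$, contrary to $(*)$.

\smallskip
\emph{Step 3. The vectors $e_{1},\ldots,e_{6}$.}
In the rest of the proof, $i,j,k,l$ denote distinct elements of $\{1,\ldots,6\}$. We have $\omega_{1}\omega_{2}\omega_{3}\neq 0$. Fix $i$. The five elements $[e_{i},e_{j}]$ are linearly independent over $\lambda$, as one sees by multiplying by the product of two brackets on the four indices different from $i$ and $j$. Their supports are planes which meet pairwise, by Step 1. These planes do not lie in a space of dimension $3$, since the exterior square of such a space has dimension $3$. Hence they contain a common line $\lambda x_{i}$.

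As $[e_{i},e_{k}][e_{j},e_{l}]\neq 0$, the vectors $x_{i}$ and $x_{j}$ are independent. Thus $[e_{i},e_{j}]=c_{ij}x_{i}x_{j}$ with $c_{ij}=c_{ji}\neq 0$, and $x_{1},\ldots,x_{6}$ are independent. Step 1 gives $c_{ij}c_{kl}=c_{ik}c_{jl}$. Rescale $x_{2},\ldots,x_{6}$ so that $c_{1j}=1$ for all $j$. Then the $c_{kl}$ with $k,l\geq 2$ have a common value $c$. After dividing $x_{1}$ by $c$, we have $[e_{i},e_{j}]=c\,x_{i}x_{j}$ for all $i,j$.

\smallskip
\emph{Step 4. Construction of $\psi$.}
Let $a\in V$. By Step 1, the element $[a,e_{i}]x_{i}$ of degree $3$ is annihilated by $x_{1},\ldots,x_{6}$, so it is zero by (a). Hence $[a,e_{i}]=c\,y_{i}x_{i}$ for some $y_{i}\in\Omega$. The identity $[a,e_{i}][e_{j},e_{k}]=-[a,e_{j}][e_{i},e_{k}]$ reads $(y_{i}-y_{j})x_{i}x_{j}x_{k}=0$. Since $k$ is arbitrary, $y_{i}-y_{j}\in\lambda x_{i}+\lambda x_{j}$. Comparing coordinates in a basis containing the $x_{i}$, we find a unique vector $\psi(a)$ such that
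\[[a,e_{i}]=c\,\psi(a)x_{i}\quad\text{for all } i.\]
By uniqueness, $\psi$ is additive. Finally, the identity $[a,b][e_{i},e_{j}]=-[a,e_{i}][b,e_{j}]$ shows that $[a,b]-c\,\psi(a)\psi(b)$ is annihilated by every $x_{i}x_{j}$. Applying (a) twice, we conclude that it is zero.
\end{proof}

Let $\kappa$ be a field of characteristic $p$. We call a linear map $\phi:\Lambda^{2}V\to k_{2}(\kappa)$ \emph{admissible} if $\phi(R)=0$ and $\phi(s)$ has length at most $r$ for all $s\in\Sigma$.

\begin{proposition}\label{unramified}
If $\phi:\Lambda^{2}V\to k_{2}(\kappa)$ is admissible, then $u(\phi)\in k_{2N}(\kappa)$ has zero residue at every discrete valuation of $\kappa$.
\end{proposition}
\begin{proof}
Suppose that $\partial u(\phi)\neq 0$ at a valuation with residue field $\lambda$. By (\ref{delta}) and the injectivity of $\dlog$, the coefficient of $\tau$ in $u(\delta\phi)=\delta(u(\phi))$ is nonzero. By Lemmas \ref{lengthdelta} and \ref{linear},
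\[\delta\phi(a\wedge b)=c\,\psi(a)\psi(b),\qquad \psi(a)=\psi_{0}(a)+\rho(a)\tau,\]
where $c\in\lambda^{\times}$ and the maps $\psi_{0}:V\to\Omega^{1}_{\lambda}$ and $\rho:V\to\lambda$ are additive. Since $u(\delta\phi)=c^{N}\psi(e_{1})\cdots\psi(e_{2N})$, the vectors $\psi(e_{i})$ are independent, and $\rho(e)\neq 0$ for some $e\in\{e_{1},\ldots,e_{2N}\}$. Let $J$ be the set of the other $e_{i}$.

Put $\chi=\dlog\circ\,\partial\circ\phi$. Every value of $\chi$ has the form $\dlog f$ with $f\in\lambda^{\times}$, and $\chi(R)=0$. By (\ref{delta}),
\[\chi(a\wedge b)=c\big(\rho(a)\psi(b)-\rho(b)\psi(a)\big).\]
Define $\ell(a)=\rho(a)/\rho(e)$ and $\eta(a)=\chi(e\wedge a)$. The forms $\eta(a)$ with $a\in J$ are independent over $\lambda$, and for all $a,b\in V$ we have
\begin{equation}\label{chi}
\chi(a\wedge b)=\ell(a)\eta(b)-\ell(b)\eta(a).
\end{equation}

We claim that $\ell$ takes values in $\Fp$. The forms $\chi(a\wedge b)$, $\eta(a)$, and $\eta(b)$ are closed, so (\ref{chi}) gives
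\begin{equation}\label{closed}
d\ell(a)\wedge\eta(b)=d\ell(b)\wedge\eta(a).
\end{equation}
Let $a\in J$. By (\ref{closed}), the $2$-form $d\ell(a)\wedge\eta(a)$ is annihilated by $\eta(b)$ for all $b\in J$. It is zero by (a), so $d\ell(a)=m_{a}\eta(a)$ for some $m_{a}\in\lambda$. For distinct $a,b\in J$, equation (\ref{closed}) gives $m_{a}=-m_{b}$. Differentiating $d\ell(a)=m_{a}\eta(a)$, we get $dm_{a}\wedge\eta(a)=0$. Thus $dm_{a}=-dm_{b}$ is a multiple of both $\eta(a)$ and $\eta(b)$, so it is zero. Write $m_{a}=g^{p}$. Then $0=\mathcal{C}(d\ell(a))=g\,\eta(a)$. We conclude that $d\ell(a)=0$ for all $a\in J$.

For arbitrary $a\in V$, equation (\ref{closed}) now shows that $d\ell(a)\wedge\eta(b)=0$ for all $b\in J$. Hence $d\ell(a)=0$, and $\ell(a)=h(a)^{p}$ for some $h(a)\in\lambda$. We apply $\mathcal{C}$ to (\ref{chi}) and subtract the result from (\ref{chi}). This gives
\[\big(\ell(a)-h(a)\big)\eta(b)=\big(\ell(b)-h(b)\big)\eta(a).\]
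Choosing $b\in J$ with $\eta(b)\notin\lambda\eta(a)$, we obtain $h(a)=\ell(a)=h(a)^{p}$. The claim follows.

Thus $\ell\in V^{*}$. Let $\iota:\Lambda^{2}V\to V$ be the contraction $a\wedge b\mapsto\ell(a)b-\ell(b)a$. By (\ref{chi}) we have $\chi=\eta\circ\iota$, so $\eta$ vanishes on $\iota(R)$. Fix $b\in J$. If $\ell'\in V^{*}$ vanishes on $\iota(R)$, then $\ell\wedge\ell'$ vanishes on $R$, and (B) gives $\ell'(\iota(e\wedge b))=0$. Therefore $\iota(e\wedge b)\in\iota(R)$, and
\[\eta(b)=\chi(e\wedge b)=\eta(\iota(e\wedge b))=0.\]
This contradicts the independence of the forms $\eta(b)$, $b\in J$.
\end{proof}

\section{Zero-cycles on classifying spaces}\label{cycles}

Let $S$, $\gmu$, $r$ be as in Proposition \ref{titsclasses}, and let $V$, $R$, $e_{i}$, $\Sigma$ be as in Section \ref{charp}. The natural map $\Fp^{\Sigma}\to\Lambda^{2}V/R$ is surjective; let $Z$ be its kernel. We define
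\begin{equation}\label{group}
C=\Hom(\Lambda^{2}V/R,\gmu)\subset\gmu^{\Sigma},\qquad G=S^{\Sigma}/C.
\end{equation}
There is a central extension
\[1\to\Hom(Z,\gmu)\to G\to(S/\gmu)^{\Sigma}\to 1.\]
Let $(\xi_{s})_{s\in\Sigma}$ be a family of $S/\gmu$-torsors over a field $L\supset\Qb$, with Tits classes $\alpha_{s}$. By the exact sequence in cohomology, the family lifts to a $G$-torsor if and only if $\sum z_{s}\alpha_{s}=0$ for all $(z_{s})\in Z$. Hence every $G$-torsor $\xi$ over $L$ defines a linear map
\[\phi_{\xi}:\Lambda^{2}V\to k_{2}(L),\qquad \phi_{\xi}(R)=0,\qquad \phi_{\xi}(s)=\alpha_{s}\ \text{ for } s\in\Sigma.\]
We put $u(\xi)=u(\phi_{\xi})\in k_{2N}(L)$. Proposition \ref{titsclasses} has the following consequence.

\begin{lemma}\label{torsors}
\textup{(i)} Let $\phi:\Lambda^{2}V\to k_{2}(L)$ be a linear map such that $\phi(R)=0$ and every $\phi(a\wedge b)$ is a symbol. Then $\phi=\phi_{\xi}$ for some $G$-torsor $\xi$ over $L$.

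\textup{(ii)} If $\xi$ is a $G$-torsor over a valued field $(L,w)$, then $\red_{w}\circ\,\phi_{\xi}$ is admissible. \qed
\end{lemma}

Let $A$ be an abelian variety over $\Qb$ with good reduction $\bar{A}$ at $v$. Set $K=\Qb(A)$ and $\mathbf{k}=\overline{\mathbb{F}}_{p}(\bar{A})$. The generic point of $\bar{A}$ defines an extension of $v$ to $K$, also denoted by $v$, with value group $\Q$ and residue field $\mathbf{k}$. For a rational function field in a variable $t$, we write $\spe_{0}$ and $\spe_{\infty}$ for the specializations defined by the uniformizers $t$ and $t^{-1}$.

\begin{lemma}\label{reciprocity}
Let $L/K(t)$ be a finite extension, let $\xi$ be a $G$-torsor over $L$, and let $z=\Nm_{L/K(t)}u(\xi)$. Then $\red_{v}\spe_{0}(z)=\red_{v}\spe_{\infty}(z)$ in $k_{2N}(\mathbf{k})$.
\end{lemma}
\begin{proof}
For $\epsilon\in\Q$, let $w_{\epsilon}$ be the valuation on $K(t)$ given by
\[w_{\epsilon}\Big(\sum a_{i}t^{i}\Big)=\min_{i}\big(v(a_{i})+i\epsilon\big).\]
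Its residue field is $\mathbf{k}(y)$, where $y$ is the class of $t/c$ for a constant $c\in\Qb$ with $v(c)=\epsilon$. Put $z_{\epsilon}=\red_{w_{\epsilon}}(z)$.

\smallskip
\emph{Step 1. The class $z_{\epsilon}$ belongs to $k_{2N}(\mathbf{k})$.}
We descend to discrete valuations. Let $w_{1},\ldots,w_{m}$ be the extensions of $w=w_{\epsilon}$ to $L$. The field $K(t)$ is the union of the fields $M=F_{0}(A)(t)$, where $F_{0}$ runs over the sufficiently large number fields. The restriction of $w$ to $M$ is discrete, with residue field $\mathbf{k}_{0}(y)$ for a subfield $\mathbf{k}_{0}$ of $\mathbf{k}$.

For $F_{0}$ large enough, $L=M'\otimes_{M}K(t)$ for a finite extension $M'/M$, and $\phi_{\xi}$ comes from a linear map $\phi':\Lambda^{2}V\to k_{2}(M')$ vanishing on $R$. Then $z$ is the image of $z'=\Nm_{M'/M}u(\phi')$. Since $M'\otimes_{M}K(t)$ is a field, every extension of $w|_{M}$ to $M'$ is the restriction of some $w_{j}$. We enlarge $F_{0}$ further so that the following finitely many conditions hold.
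\begin{itemize}
\item The class $z'$ is a sum of symbols of $w$-units.
\item For each $j$, every value of $\phi'$ is a sum of symbols of $w_{j}$-units.
\item For each $w'=w_{j}|_{M'}$, the reduction $\phi'_{w'}:\Lambda^{2}V\to k_{2}(\kappa(w'))$ of $\phi'$ is admissible.
\end{itemize}
The first two can be achieved because every nonzero element of a valued field is a unit times a $p$-th power. The third can be achieved by Lemma \ref{torsors}(ii), because differential forms commute with directed unions of fields.

Let $\pi$ be a uniformizer of $M$, and let $e_{w'}$ be the ramification index of an extension $w'$ of $w|_{M}$ to $M'$. The reduction of $z'$ is
\[\bar{z}'=\partial\big(\{\pi\}z'\big)=\sum_{w'}\Nm\,\partial_{w'}\big(\{\pi\}u(\phi')\big)=\sum_{w'}e_{w'}\Nm\,u(\phi'_{w'}),\]
where $\Nm$ is the norm from $\kappa(w')$ to $\mathbf{k}_{0}(y)$. By Proposition \ref{unramified}, all residues of each $u(\phi'_{w'})$ vanish. Hence $\bar{z}'$ has zero residue at every closed point of $\mathbb{P}^{1}_{\mathbf{k}_{0}}$. By Milnor's exact sequence, $\bar{z}'\in k_{2N}(\mathbf{k}_{0})$. Its image $z_{\epsilon}$ therefore lies in $k_{2N}(\mathbf{k})$.

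\smallskip
\emph{Step 2. Variation of $\epsilon$.}
By Step 1, $z_{\epsilon}=\spe_{0}(z_{\epsilon})=\spe_{\infty}(z_{\epsilon})$, where the specializations refer to the variable $y$. Write $z$ as a sum of symbols whose entries are polynomials in $t$. For such an entry $f=\sum a_{i}t^{i}$, let $i_{-}(\epsilon)$ and $i_{+}(\epsilon)$ be the smallest and the largest index at which $v(a_{i})+i\epsilon$ is minimal. Then
\[\spe_{0}\red_{w_{\epsilon}}\{f\}=\red_{v}\{a_{i_{-}(\epsilon)}\},\qquad \spe_{\infty}\red_{w_{\epsilon}}\{f\}=\red_{v}\{a_{i_{+}(\epsilon)}\}.\]
Call $\epsilon$ a break if $i_{-}(\epsilon)\neq i_{+}(\epsilon)$ for some entry. There are finitely many breaks, and they are rational. If $\epsilon<\epsilon'$ and no break lies strictly between them, then $i_{-}(\epsilon)=i_{+}(\epsilon')$ for every entry. Hence
\[z_{\epsilon}=\spe_{0}(z_{\epsilon})=\spe_{\infty}(z_{\epsilon'})=z_{\epsilon'}.\]
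Thus $z_{\epsilon}$ does not depend on $\epsilon$. For $\epsilon\gg 0$ the minimum is attained at the lowest term of each entry, so $z_{\epsilon}=\red_{v}\spe_{0}(z)$. For $\epsilon\ll 0$ it is attained at the highest term, so $z_{\epsilon}=\red_{v}\spe_{\infty}(z)$.
\end{proof}

Choose an embedding $G\subset\gGL_{m}$ over $\Qb$. The variety $B=\gGL_{m}/G$ is a model of $BG$. Let $X$ be a smooth projective compactification of $B$. For a point $x$ of $B$ with values in a field, let $\xi_{x}$ be the fiber of the $G$-torsor $\gGL_{m}\to B$ at $x$.

\begin{proposition}\label{zerocycles}
There is a homomorphism $\theta:\CH_{0}(X_{K})\to k_{2N}(\mathbf{k})$ such that
\[\theta([x])=\red_{v}\Nm_{K(x)/K}u(\xi_{x})\]
for every closed point $x$ of $B_{K}$.
\end{proposition}
\begin{proof}
The formula defines $\theta$ on the group $Z_{0}(B_{K})$ of zero-cycles. We use the moving lemma for the cycle complex of a smooth projective variety: the cycles meeting a given finite collection of closed subsets properly, on all faces, form a quasi-isomorphic subcomplex \cite[Part I, Chapter II, \S3.5]{Lev}. We apply it to the components of $X_{K}\setminus B_{K}$. In the lowest degree it shows that $Z_{0}(B_{K})\to\CH_{0}(X_{K})$ is surjective and that its kernel is generated by the cycles $g_{*}\operatorname{div}(t)$. Here $g:D\to X_{K}$ is a morphism from a smooth projective integral curve over $K$, and $t$ is a rational function defining a finite map $D\to\mathbb{P}^{1}_{K}$ whose zeros and poles are mapped by $g$ into $B_{K}$.

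For such a pair $(g,t)$, let $\xi$ be the pull-back of the torsor to $L=K(D)$, and put $z=\Nm_{L/K(t)}u(\xi)$. At a zero or pole $x$ of $t$, the torsor extends to the local ring of $D$. Hence the Tits classes, and so $u(\xi)$, are unramified at $x$, and $u(\xi)$ specializes to $u(\xi_{g(x)})_{K(x)}$. Therefore
\[\spe_{0}(z)=\partial_{0}\big(\{t\}z\big)=\sum_{t(x)=0}\operatorname{ord}_{x}(t)\,\Nm_{K(x)/K}\big(u(\xi_{g(x)})_{K(x)}\big),\]
and similarly at infinity with $t^{-1}$ in place of $t$. By the projection formula,
\[\theta\big(g_{*}\operatorname{div}(t)\big)=\red_{v}\spe_{0}(z)-\red_{v}\spe_{\infty}(z).\]
This is zero by Lemma \ref{reciprocity}.
\end{proof}

\section{Counterexamples for a homogeneous Dynkin type}\label{final}

It remains to choose $V$, $R$, and $A$ so that $\theta$ is nonzero on cycles of degree $0$. We use the following theorem on the existence of valuations. It is the case of coefficients $\Z/p$ in the main theorem on C-pairs of Topaz \cite{Top}, which builds on the theory of rigid elements \cite{AEJ}, \cite{Efr}.

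\begin{theorem}[\cite{Top}]\label{pairs}
Let $K$ be a field and let $\ell,\ell':K^{\times}/\{\pm1\}\to\Fp$ be linearly independent homomorphisms such that
\begin{equation}\label{cpair}
\ell(x)\ell'(1-x)=\ell'(x)\ell(1-x)
\end{equation}
for all $x\in K\setminus\{0,1\}$. Then some nonzero linear combination of $\ell$ and $\ell'$ vanishes on the units of a valuation ring of $K$.
\end{theorem}

Let $E$ be an elliptic curve over $\Qb$ whose $j$-invariant is an algebraic integer reducing at $v$ to the $j$-invariant of an ordinary curve. Then $E$ extends to an elliptic curve over every valuation ring of $\Qb$, and its reduction $\bar{E}$ at $v$ is ordinary. Choose a point $P\in E$ of order $p$ whose reduction $\bar{P}$ is not the origin, and a function $f$ on $E$ with divisor $p(P)-p(O)$. We take $A=E^{2N}$ and keep the notation $K$ and $\mathbf{k}$ of Section \ref{cycles}. Let $f_{i}\in K^{\times}$ be the pull-back of $f$ under the $i$-th projection, and let $e_{i}$ be its class in $K^{\times}/K^{\times p}$.

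\begin{lemma}\label{model}
\textup{(i)} The class $\red_{v}\{f_{1},\ldots,f_{2N}\}\in k_{2N}(\mathbf{k})$ is nonzero.

\textup{(ii)} There are a finite dimensional subspace $V\subset K^{\times}/K^{\times p}$ containing the $e_{i}$ and a subspace $R\subset\Lambda^{2}V$, spanned by elements of the form $x\wedge(1-x)$, which satisfy \textup{(B)}.
\end{lemma}
\begin{proof}
Let $\mathcal{O}$ be a valuation ring of $\Qb$ and let $\mathcal{E}$ be an elliptic curve over $\mathcal{O}$ extending $E$. The point $P$ extends to a section killed by $p$. By Abel's theorem \cite[Theorem 2.1.2]{KM}, the divisor $p(P)-p(O)$ on $\mathcal{E}$ is principal. It is therefore the divisor of a constant multiple of $f$.

(i) Take for $\mathcal{O}$ the valuation ring of $v$. The reduction $\bar{f}$ of this multiple of $f$ has divisor $p(\bar{P})-p(\bar{O})$. It is not a $p$-th power, since $\bar{P}\neq\bar{O}$. Hence $\dlog\bar{f}\neq 0$, and the product of its $2N$ pull-backs to $\bar{E}^{2N}$ is nonzero. This product is $\dlog\red_{v}\{f_{1},\ldots,f_{2N}\}$.

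(ii) Let $\mathcal{O}'$ be any valuation ring of $K$, and take $\mathcal{O}=\mathcal{O}'\cap\Qb$. Locally on $\mathcal{E}$, the function $f$ is a unit times a $p$-th power. The $i$-th projection extends to a morphism $\operatorname{Spec}\mathcal{O}'\to\mathcal{E}$ by the valuative criterion of properness. Hence
\begin{equation}\label{units}
f_{i}\in\mathcal{O}'^{\times}K^{\times p}\quad\text{for all } i.
\end{equation}

Consider the set $\Pi$ of pairs $(\ell,\ell')$ of homomorphisms $K^{\times}\to\Fp$ such that $\ell\wedge\ell'$ is nonzero on some $e_{i}\wedge e_{j}$. It is closed in the profinite group $\Hom(K^{\times},\Fp)^{2}$, hence compact. No pair in $\Pi$ satisfies (\ref{cpair}) for all $x$. Indeed, $-1$ is a $p$-th power in $K$, so Theorem \ref{pairs} would apply to such a pair. By (\ref{units}), a nonzero linear combination of $\ell$ and $\ell'$ would vanish on all $e_{i}$, and then $\ell\wedge\ell'$ would vanish on all $e_{i}\wedge e_{j}$.

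For a fixed $x$, the condition (\ref{cpair}) is closed. By compactness, there are $x_{1},\ldots,x_{h}\in K\setminus\{0,1\}$ such that no pair in $\Pi$ satisfies (\ref{cpair}) for all of them. Let $V$ be spanned by the $e_{i}$ and the classes of the $x_{j}$ and $1-x_{j}$. Let $R$ be spanned by the elements $x_{j}\wedge(1-x_{j})$. Every linear form on $V$ extends to $K^{\times}/K^{\times p}$, so (B) holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainintro}]
The group $S$ is defined over $\Qb\subset F$. Choose $\gmu$ and $r$ by Proposition \ref{titsclasses}, put $N=r(4r+1)$, and choose $V$ and $R$ by Lemma \ref{model}. Let $G=S^{n}/C$ be the group (\ref{group}), where $n=|\Sigma|$. Let $B\subset X$ be as in Section \ref{cycles}.

The map $\Lambda^{2}V\to k_{2}(K)$ given by $a\wedge b\mapsto\{a,b\}$ is well defined because $-1$ is a $p$-th power, and it vanishes on $R$ by the Steinberg relation. By Lemma \ref{torsors}(i), it equals $\phi_{\xi}$ for some $G$-torsor $\xi$ over $K$. By Hilbert's Theorem 90, $\xi\simeq\xi_{x}$ for some $x\in B(K)$. Let $x_{0}\in B(\Qb)$, so that $\xi_{x_{0}}$ is trivial. By Proposition \ref{zerocycles} and Lemma \ref{model}(i),
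\[\theta([x]-[x_{0}])=\red_{v}\{f_{1},\ldots,f_{2N}\}\neq 0.\]
The target of $\theta$ is killed by $p$. Hence $[x]-[x_{0}]$ is not divisible by $p$ in $\CH_{0}(X_{K})$.

The same holds over $L=F(A)$. Otherwise the class would be divisible by $p$ over $K(Y)$ for some smooth variety $Y$ over $\Qb$, and specialization at a point of $Y(\Qb)$ would make it divisible by $p$ over $K$. Thus $A_{0}(X_{L})/p\neq 0$.

The group $A_{0}(X_{L})$ is a stable birational invariant of the smooth projective variety $X_{F}$, and it vanishes if $X_{F}$ is retract rational (see \cite[\S1]{CTP}). The theorem follows.
\end{proof}

\end{document}
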